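\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\Q}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\top}
\newcommand{\Dm}{\bm{\Delta}^m}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\p}{\mathbf P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{cond}{Condition}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}

\title{Fast Rates for Random Low-Rank Density Matrices\\
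under Arbitrary Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Tractable methods for low-rank trace regression are known to attain
the parametric rate only under assumptions on the design, such as restricted
strong convexity. Rank-constrained least squares needs no such assumption, but
it is not tractable. We show that for a randomly drawn target the assumption can
be dropped. For every design, every fixed $\epsilon>0$ and any polynomially
bounded signal-to-noise ratio, a polynomial-time estimator has prediction error
at most $\sigma^2 rm^{1+\epsilon}/n$ for a random $m\times m$ density matrix of
rank $r$. Without noise, the matrix itself is recovered whenever the design has
a polynomially bounded condition number on matrices of rank $rm^{\epsilon}$.
Least squares over the set of density matrices can fail at both tasks.

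\medskip\noindent Both results follow from a general theorem: any quadratic map
of a $d$-dimensional standard Gaussian vector can be denoised in polynomial time
with squared error $\sigma^2d^{1+\epsilon}$. The factor $d^\epsilon$ becomes
polylogarithmic in quasi-polynomial time. The estimator uses a weighted trace
penalty. Its weights come from differentiating an estimator for a noisier
problem whose rank is larger by two.
\end{abstract}

\section{Introduction}\label{sec:intro}

We consider the estimation of a matrix $B^*$ of rank $r$ in the set
$\Dm=\{B\in\HH^m: B\succeq0,\ \tr(B)=1\}$ of density matrices, the matrix
analog of the simplex. Here $\HH^m$ is the space of Hermitian $m\times m$
matrices. The observations are
\begin{equation}\label{eq:model}
Y=\X(B^*)+\sigma\xi,\qquad \X(B)=(\scp{X_i}{B})_{i=1}^n,\qquad \xi\sim N(0,I_n),
\end{equation}
with known $X_1,\dots,X_n\in\HH^m$ and known $\sigma$. The prediction error of
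an estimator $\wh B$ is $\nm{\X(\wh B-B^*)}_2^2/n$. Since $B^*$ has of order
$rm$ parameters, one hopes for the \emph{fast rate} $\sigma^2rm/n$. The design
$\X$ is often not under the control of the analyst.
\begin{itemize}
\item \emph{Quantum state tomography.} The hardware dictates the observables,
and some are measured far more precisely than others.
\item \emph{Phase retrieval and covariance sketching.} Here $X_i=a_ia_i^H$, and
the vectors $a_i$ may be strongly correlated.
\item \emph{Matrix completion.} The observed entries may follow an irregular
pattern.
\end{itemize}
Known guarantees for tractable estimators deteriorate as the design becomes
ill-conditioned, although the statistical difficulty of prediction does not
increase. We show that for typical targets this loss is almost entirely
avoidable.

\paragraph{Related work.}
Our starting point is \citet{LRS}. They show that empirical risk minimization
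(ERM) over the simplex, or over $\Dm$, adapts to sparsity or rank under a
restricted strong convexity (\textsf{RSC}) condition. They then propose a
non-convex regularizer, partly in the hope of weakening that condition, and
prove support and rank recovery for it in the case of the identity design.
Conditions of a similar kind, or specific random designs, underlie the theory
of nuclear norm regularization \citep{RFP,CP,NW,Gross}. Overparametrized
factorizations tolerate a restricted condition number that grows like a small
power of the search rank; see \citet{McRae} for an account and for a relaxation
of the upper isometry bound. Without such conditions, convex methods are known
to attain slow rates, of order $n^{-1/2}$ \citep{RT,Kol}.

\citet{LRZZ} show that rank-constrained least squares attains the fast rate up
to a logarithm for every design. No polynomial-time algorithm is known for that
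estimator. There are conditional hardness results for related worst-case
problems, namely sparse regression \citep{ZWJ} and matrix completion
\citep{HMRW}.

The closest work is that of \citet{CMS}. For sparse \emph{vectors} with a
uniformly random support of size $s$, they obtain a prediction error of order
$\sigma\,\mathrm{poly}(s)/\sqrt n$, up to logarithms, in polynomial time and for
essentially every design. We take from them the idea of pairing a worst-case
design with a random target. Their method is a preconditioner built from
subsets of columns, and ours is unrelated to it. In cryptography, \citet{BHJKS}
use low-rank recovery to invert real quadratic maps that satisfy a general
condition, and \citet{BBKK} distinguish the output of low-degree maps from a
product distribution. We know of no earlier polynomial-time estimator that
approaches the fast rate in \eqref{eq:model} for every design, even for a
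uniformly random $B^*$ of rank one.

We use several known ideas. The Jacobian of a good denoiser approximates the
projection on the tangent space of the signal set \citep{AB,KSSHD}. Reweighted
trace penalties go back to \citet{FHB}. Gaussian data can be split into
independent copies by adding noise \citep{Nem}, and confidence can be amplified
by a median \citep{NY}.

\paragraph{Outline and contributions of the paper.}
In \S\ref{sec:basic} we state our conditions and show that ERM can fail under
them. The main result, on denoising arbitrary quadratic maps of a Gaussian
vector, is in \S\ref{sec:quadratic}. Its key ingredient is an inequality that
controls the derivative of an averaged denoiser by the risk of the denoiser
alone. In \S\ref{sec:density} we derive three results on density matrices: the
fast rate up to a factor $m^\epsilon$ for every design, exact recovery under
polynomial conditioning, and prediction of new observables drawn from an
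arbitrary distribution. The paper is theoretical, and the exponents in our
running times are large. The proofs are in the appendix.

\paragraph{Notation.}
For matrices, $\nm{\cdot}_q$ is the Schatten $q$-norm, and for vectors
$\nm{\cdot}_2$ is the Euclidean norm. We write $\mathbb S^d$ for the real
symmetric $d\times d$ matrices, $\Delta^r$ for the probability simplex in
$\R^r$, and $Df$ for the Jacobian of $f$. A standard Gaussian array has
i.i.d.\ $N(0,1)$ entries. In the complex case the entries are
$(a+\mathrm ib)/\sqrt2$ with $a,b$ independent $N(0,1)$. The constants $C,c>0$
may change from line to line. Running times are expected numbers of real
arithmetic operations, Gaussian draws and spectral decompositions.

\section{Random targets and the limits of ERM}\label{sec:basic}

Fix an integer $r_0\ge1$. We use the two usual models of a random state.

\begin{cond}[Random target]\label{cond:target}
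The matrix $B^*$ is independent of the design and of the noise, and one of the
following holds.
\begin{itemize}
\item[\emph{(W)}] $B^*=GG^H/\nm{G}_2^2$, where $G\in\C^{m\times r}$ is standard
Gaussian and $1\le r\le m$.
\item[\emph{(H)}] $B^*=U\diag(\phi)U^H$, where $r\le r_0$, the spectrum
$\phi\in\Delta^r$ is arbitrary, and $U\in\C^{m\times r}$ is uniformly
distributed among matrices with orthonormal columns.
\end{itemize}
\end{cond}

Model (W) is the complex, unit-trace version of the model in the simulations of
\citet{LRS}. For $r=1$, both models give a uniformly random pure state.

For prediction we assume nothing about the geometry of the design. Recovery of
$B^*$ itself requires some form of injectivity, and we use the following one.

\begin{cond}[Polynomial conditioning at rank $\bar r$ with exponent $\alpha$]
\label{cond:poly}
For all $\Phi\in\HH^m$ of rank at most $\bar r$,
\[
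m^{-\alpha}\nm{\Phi}_2\le\nm{\X(\Phi)}_2\le\nm{\Phi}_2 .
\]
\end{cond}

The upper bound is a normalization. The restricted isometry property would
require a constant close to one in place of $m^{-\alpha}$. The next result
shows that Conditions \ref{cond:target} and \ref{cond:poly} do not suffice for
ERM, that is, for a minimizer $\wh B$ of $\nm{Y-\X(B)}_2$ over $\Dm$.

\begin{prop}\label{prop:erm}
For all large even $m$ there is a design with $n=m^2/4-1$ that satisfies
Condition \ref{cond:poly} at rank $cm$ with exponent $5$ and has the following
properties. If $B^*$ is a uniformly random pure state, then with probability
tending to one:
\begin{itemize}
\item[\emph{(a)}] for $\sigma=m^{-3}$, every ERM solution has prediction error
at least $\sigma^2/2$;
\item[\emph{(b)}] for $\sigma=0$, some ERM solution satisfies
$\nm{\wh B-B^*}_2\ge1/4$.
\end{itemize}
\end{prop}

In (a) the fast rate is of order $\sigma^2/m$, so ERM loses a factor of order
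$m$. A nuclear norm penalty does not help, since it is constant on $\Dm$.

\section{Denoising quadratic maps}\label{sec:quadratic}

Let $Q_1,\dots,Q_n\in\mathbb S^d$ be arbitrary, and put
\[
\Q(W)=(\scp{Q_i}{W})_{i=1}^n,\qquad q(x)=\Q(xx^\T),\qquad
L=\max_{\nm{x}_2=1}\nm{q(x)}_2 .
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let
$\sigma>0$, let $\rho\ge\max\{2,dL/\sigma\}$, let $k\ge1$ be an integer, and put
\[
N=C_0\,k^8\rho^{2/k}\,d\log(2d).
\]
Let $y=q(x)+\sigma\xi$, where $x\in\R^d$ and $\xi\in\R^n$ are independent and
standard Gaussian. Then Algorithm \ref{alg} computes from $y$ a vector $\wh\mu$
with
\begin{equation}\label{eq:risk}
\E\nm{\wh\mu-q(x)}_2^2\le\sigma^2N .
\end{equation}
It also computes $M\in\mathbb S^n$ with $0\preceq M\preceq I$ and
\begin{equation}\label{eq:tangent}
\E\nm{I-M}_2^2\le N,\qquad \E\nm{M\,Dq(x)}_2^2\le\sigma^2N^2 .
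\end{equation}
Its running time on any input $y$ is at most
$(kdn\rho)^{C_0k}(1+\nm{y}_2^2/\sigma^2)$.
\end{theorem}

Suppose that the signal-to-noise ratio $\rho$ is polynomial in $d$. A constant
$k$ then gives $N=O(d^{1+\epsilon})$ in polynomial time, and
$k=\lceil\log\rho\rceil$ gives $N=O(d\log^9d)$ in quasi-polynomial time.

The theorem is not limited to rank one. A product of two Gaussian matrices is a
quadratic function of their entries. Hence the theorem applies to any design
for $m_1\times m_2$ matrices with Gaussian factors of rank $r$, with
$d=r(m_1+m_2)$.

\subsection{Approach}

We lower the noise level in $k$ stages. Suppose that a denoiser with risk
$\tau^2N$ is available at noise level $\tau$. After Gaussian smoothing, its
Jacobian $A$ satisfies $\E\nm{A}_2^2\lesssim N$, so it passes about $N$
directions. We would like these to include the tangent space, in the sense that
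$(I-A)Dq(x)$ is small. Up to sign, this matrix is the derivative of the bias
with respect to $x$. The bias is small, but a small function can have a large
derivative.

We get around this by raising the rank. We can add $q(g_1)+q(g_2)$ to the data,
with simulated Gaussian vectors $g_1,g_2$. The sum $q(x)+q(g_1)+q(g_2)$ does not
change when $x,g_1,g_2$ are rotated among themselves. Because of this symmetry,
averaging over $g_1,g_2$ gains one derivative in $x$, at no cost in the
dimension.

\begin{lemma}\label{lem:smooth}
Let $f:\R^{d\times3}\to\R$ be continuously differentiable, with $f$ and
$\nabla f$ of polynomial growth. Suppose that $f(\Gamma O)=f(\Gamma)$ for all
$\Gamma$ and all orthogonal $3\times3$ matrices $O$. For standard Gaussian
$\Gamma=(x,g_1,g_2)$, put $\bar f(x)=\E[f(\Gamma)\mid x]$. Then
\[
\E\bar f(x)^2+\E\nm{\nabla\bar f(x)}_2^2\le\E f(\Gamma)^2 .
\]
\end{lemma}

Thus a denoiser for the problem of higher rank yields a matrix $M$ that almost
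annihilates the tangent space and differs from $I$ in about $N$ directions. In
those directions we keep the raw data. In the others we use a weighted trace
penalty. Given $M\in\mathbb S^n$, $v\in\R^n$ and $s,\theta,\gamma>0$, define
\begin{equation}\label{eq:Psi}
\begin{gathered}
S_i=\sum_{l=1}^nM_{il}Q_l,\qquad V=\sum_{i=1}^nS_i^2,\\
\Psi(W)=\nm{M(v-\Q(W))}_2^2+s\theta\scp{V}{W}+\gamma(\tr W)^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:slow}
Let $0\preceq M\preceq I$ and $W_0\succeq0$ be fixed, and let
$v=\Q(W_0)+s\xi$ with $\xi$ standard Gaussian. If $\wh W\succeq0$ satisfies
$\Psi(\wh W)\le\min_{W\succeq0}\Psi(W)+s^2$, then, with $\ell=2+\log d$,
\[
\E\nm{M\Q(\wh W-W_0)}_2^2\le
s\theta\scp{V}{W_0}+\gamma(\tr W_0)^2+\frac{s^2\ell^2}{\theta^2\gamma}+s^2 .
\]
\end{lemma}

This is a bound of slow-rate type, and it needs no condition on the design. The
weight $V$ is the matrix variance needed to dominate the noise. The two lemmas
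fit together because
\[
\scp{V}{xx^\T}=\tfrac14\nm{M\,Dq(x)}_2^2 ,
\]
so the penalty at the truth is the quantity that Lemma \ref{lem:smooth} makes
small.

\subsection{The estimator}

Put $\Lambda=(k+1)\rho^{1/k}$ and $K=\lceil(kdn\rho)^{C_1}\rceil$, where $C_1$
is a large absolute constant. For $0\le j\le k$ let
\[
R_j=1+2(k-j),\qquad \tau_j=\Lambda^{k-j}\sigma,\qquad
N_j=64\,(1+3/k)^{2j}\,k^6\Lambda^2\ell d .
\]
The randomized map $F_j$ below is a denoiser for rank $R_j$ and noise level
$\tau_j$.

\begin{algo}\label{alg}
Let $F_0\equiv0$. For $j\ge1$ put $s^2=(1+1/k)\tau_j^2$ and
$b^2=\tau_{j-1}^2-(k+1)\tau_j^2$, and compute $F_j(y)$ as follows. All draws
are independent and standard Gaussian.
\begin{enumerate}
\item \emph{Split.} Draw $\omega\in\R^n$. Put $u=y+\sqrt k\,\tau_j\omega$ and
$v=y-\tau_j\omega/\sqrt k$.
\item \emph{Differentiate.} Draw $G'_l\in\R^{d\times2}$ and $\zeta_l\in\R^n$
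for $l\le K$. Put
\[
\wh A=\frac1{Kb}\sum_{l=1}^K
F_{j-1}\big(u+\Q(G'_lG_l'^\T)+b\zeta_l\big)\,\zeta_l^\T .
\]
\item \emph{Clip.} Obtain $M$ from $((I-\wh A)^\T(I-\wh A))^{1/2}$ by replacing
all eigenvalues above $1$ by $1$.
\item \emph{Regress.} Put $\theta=(8\ell d/N_{j-1})^{1/2}/\tau_{j-1}$ and
$\gamma=s\ell/(\theta R_jd)$. By projected gradient descent from $0$, find
$\wh W\succeq0$ with $\Psi(\wh W)\le\Psi(0)$ and
$\Psi(\wh W)\le\min_{W\succeq0}\Psi(W)+s^2$.
\item Return $F_j(y)=(I-M)v+M\Q(\wh W)$.
\end{enumerate}
The output is $\wh\mu=F_k(y)$, together with the matrix $M$ of this outermost
call.
\end{algo}

\subsection{Confidence}

Theorem \ref{thm:main} is a bound on average over $x$. Repeating the algorithm
does not by itself help for an unfavorable $x$. Raising the rank once more does
help, and it makes the set of such $x$ very small.

\begin{lemma}\label{lem:amplify}
Let $t\ge1$, $R=\lceil t^2\rceil$ and $T=\lceil8t\rceil$. Let $\mathcal T$ be a
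linear map from $\mathbb S^d$ to a Euclidean space, and let
$\Gamma\in\R^{d\times R}$ be standard Gaussian. Suppose that a randomized
procedure, given $\Q(\Gamma\Gamma^\T)+\sqrt T\sigma\xi$, returns a point within
$\delta$ of $\mathcal T(\Gamma\Gamma^\T)$ with probability at least $1-1/250$.
Then, given $q(x)+\sigma\xi$ with $x$ standard Gaussian, $T$ calls of the
procedure yield a point within $3\delta$ of $\mathcal T(xx^\T)$ with probability
at least $1-2e^{-t}$.
\end{lemma}

\section{Application to density matrices}\label{sec:density}

In this section $\epsilon\in(0,1)$, $\alpha\ge1$ and $r_0$ are fixed, and $m$
is sufficiently large in terms of them. The exponents in the running times, and
the constants in the proofs, depend only on these three numbers.

\paragraph{Prediction.}
The only requirement on $\X$ is that the signal-to-noise ratio be polynomially
bounded. This holds, for instance, if $\nm{X_i}_\infty\le1$ and both $n$ and
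$1/\sigma$ are polynomial in $m$.

\begin{theorem}\label{thm:pred}
There is a randomized estimator $\wh B\in\Dm$, computable from $(\X,Y,\sigma)$
in time polynomial in $m$ and $n$, with the following property. Let $\X$ be any
design with $\max_{B\in\Dm}\nm{\X(B)}_2\le m^\alpha\sigma$, and let Condition
\ref{cond:target} hold. Then, with probability at least
$1-\exp(-m^{\epsilon/5})$,
\[
\frac1n\nm{\X(\wh B-B^*)}_2^2\le\frac{\sigma^2\,r\,m^{1+\epsilon}}{n}.
\]
\end{theorem}

The estimator is not told the rank, the spectrum, or which of (W) and (H)
holds.

\paragraph{Noiseless measurements.}
By \eqref{eq:tangent}, the algorithm also locates the tangent space. Under
Condition \ref{cond:poly}, this is enough to find the range of $B^*$.

\begin{theorem}\label{thm:exact}
Let $\sigma=0$, and let $\X$ satisfy Condition \ref{cond:poly} at rank
$rm^\epsilon$ with exponent $\alpha$. Let Condition \ref{cond:target} hold,
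with $\min_c\phi_c\ge m^{-\alpha}$ in case \emph{(H)}. There is a randomized
algorithm that, given $(\X,Y,r)$, produces matrices $\wh B_1,\wh B_2,\dots$,
each in time polynomial in $m$ and $n$, such that with probability at least
$1-\exp(-m^{\epsilon/5})$,
\[
\nm{\wh B_i-B^*}_2\le2^{-2^i}\qquad\text{for all }i\ge1 .
\]
\end{theorem}

The exponent $\alpha$ is arbitrary and need not be small relative to
$\epsilon$. Theorems \ref{thm:pred} and \ref{thm:exact} both apply to the
design of Proposition \ref{prop:erm}.

\paragraph{New observables.}
Since $\wh B$ in Theorem \ref{thm:pred} need not have low rank, its in-sample
error does not directly control its error on new observables. The following
result is obtained by treating the new observable as part of the design.

\begin{coro}\label{cor:pac}
Let $X_0,X_1,\dots,X_n$ be i.i.d.\ from an arbitrary unknown distribution on
$\{X\in\HH^m:\nm{X}_\infty\le1\}$. Let $n\le m^\alpha$ and
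$m^{-\alpha}\le\sigma\le1$, and let Condition \ref{cond:target} hold. From
$X_0$ and the data \eqref{eq:model}, one can compute in polynomial time a
number $\wh y_0$ with
\[
\p\big(|\wh y_0-\scp{X_0}{B^*}|>\sigma\big)\le rm^{1+\epsilon}/n .
\]
\end{coro}

Noiseless data are covered by adding noise of level $m^{-\alpha}$. So
$rm^{1+\epsilon}/\delta$ exact measurements suffice to predict a new one to any
fixed inverse-polynomial precision, with failure probability $\delta$. The
bound of \citet{Aar} holds for every state and is logarithmic in $m$, but it is
polynomial in the inverse precision.

\section{Conclusion}

For random low-rank targets, restricted strong convexity is not needed for
polynomial-time estimation at nearly the fast rate. For exact recovery it can
be replaced by a quantitative form of injectivity.

Several questions remain open. We do not obtain a polylogarithmic factor and
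polynomial time simultaneously. Our running times are polynomial in the
signal-to-noise ratio and in the condition number, not in their logarithms. We
treat arbitrary unknown spectra only for bounded rank, and we make no claim for
worst-case targets. Finally, the nested averaging in Algorithm \ref{alg} is too
expensive for practical use, and a cheaper way to compute the weights would be
valuable.

\appendix

\section{Proof of Proposition \ref{prop:erm}}

Let $\mathbb V\subset\HH^m$ consist of the traceless matrices supported on the
upper left block of size $m/2$. Its dimension is $n$. Let $\X_0(B)$ be the
coordinate vector, in an orthonormal basis, of the projection of $B$ on
$\mathbb V$. Let $\mathcal G:\HH^m\to\R^n$ have i.i.d.\ $N(0,1/n)$ entries in an
orthonormal basis. Put $\eta=m^{-2}$ and $\X=(\X_0+\eta\mathcal G)/2$.

With probability tending to one, $\mathcal G$ has operator norm at most $4$.
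Then $\X$ has operator norm at most $1$, and $\X:\mathbb V\to\R^n$ has an
inverse of norm at most $3$. For a fixed $\Phi$ with $\nm\Phi_2=1$, bounding
the Gaussian density gives $\p(\nm{\X(\Phi)}_2\le\eta^2)\le(C\eta)^n$. The
unit-norm matrices of rank at most $\bar r$ have an $\eta^2/2$-net of size
$(C/\eta^2)^{Cm\bar r}$, by \citet[Lemma 3.1]{CP} applied to their real
$2m\times2m$ representations. For $\bar r=cm$ with $c$ small, a union bound
gives $\nm{\X(\Phi)}_2\ge\eta^2/2\ge m^{-5}$ for all of them. Fix such an $\X$.

Write $B^*=ww^H$ and split $w=(w_1,w_2)$ into halves. With probability tending
to one, $\nm{w_2}_2^2\ge1/3$ and $\sigma\nm\xi_2\le\eta$. The matrix
\[
B^\circ=\diag(w_1w_1^H,0)+\nm{w_2}_2^2\,I/m
\]
has trace one, satisfies $B^\circ\succeq I/(3m)$, and has
$\X_0(B^\circ)=\X_0(B^*)$. Hence $\nm{Y-\X(B^\circ)}_2\le5\eta$, and there is
$\Phi\in\mathbb V$ with $\nm\Phi_2\le15\eta$ and $\X(B^\circ+\Phi)=Y$. For
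large $m$ we have $B^\circ+\Phi\in\Dm$.

So every ERM solution interpolates $Y$ and has prediction error
$\sigma^2\nm\xi_2^2/n$, which proves (a). The lower right block of
$B^*-B^\circ-\Phi$ has the eigenvalue $(1-1/m)\nm{w_2}_2^2\ge1/4$, which
proves (b). \qed

\section{Proof of Lemma \ref{lem:smooth}}

Let $\bar f=\sum_{j\ge0}h_j$ be the Hermite expansion, with $h_j$ the component
of degree $j$. We use two standard facts. First,
$\E\nm{\nabla\bar f}_2^2=\sum_jj\E h_j^2$. Second, if $x,x'$ are jointly
Gaussian, each standard, with cross-covariance $\varrho I$, then
$\E h_i(x)h_j(x')$ equals $\varrho^j\E h_j^2$ for $i=j$ and is zero otherwise.

Fix $p$ and put $\varphi=\sum_{j\le p}(j+1)h_j$ and
$a_p=\sum_{j\le p}(j+1)\E h_j^2$. Then $a_p=\E[f(\Gamma)\varphi(x)]$. Both $f$
and the law of $\Gamma$ are invariant under $\Gamma\mapsto\Gamma O$. Hence
$a_p=\E[f(\Gamma)\varphi(\Gamma z)]$ for every unit vector $z\in\R^3$.
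Averaging over uniform $z$ and using Cauchy--Schwarz gives
\[
a_p^2\le\E f(\Gamma)^2\cdot\E[\varphi(\Gamma z)\varphi(\Gamma z')]
=\E f(\Gamma)^2\cdot\sum_{j\le p}(j+1)^2\,\E\scp{z}{z'}^j\,\E h_j^2 ,
\]
where $z,z'$ are independent and uniform on the unit sphere of $\R^3$. The
inner product $\scp z{z'}$ is uniform on $[-1,1]$, so
$\E\scp z{z'}^j\le1/(j+1)$. The last sum is therefore at most $a_p$, and
$a_p\le\E f(\Gamma)^2$. Let $p\to\infty$. \qed

\section{Proof of Lemma \ref{lem:slow}}

We use the following consequence of Lieb's concavity theorem
\citep[Corollary 3.3 and Lemma 4.3, applied to one summand at a time]{Tropp}.
For fixed $H,T_1,\dots,T_n\in\mathbb S^d$ and standard Gaussian $\xi$,
\begin{equation}\label{eq:tropp}
\E\tr\exp\Big(H+\sum_l\xi_lT_l\Big)\le\tr\exp\Big(H+\frac12\sum_lT_l^2\Big).
\end{equation}
Put $T_l=\sum_iM_{li}S_i$ and $Z=\sum_l\xi_lT_l$, so that
$\scp{M\xi}{M\Q(W)}=\scp ZW$ for all $W$. With $M'=(I-M^2)^{1/2}$ we have
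\[
V-\sum_lT_l^2=\sum_l\Big(\sum_iM'_{li}S_i\Big)^2\succeq0 .
\]
Let $\chi$ be the largest eigenvalue of $\theta Z-\theta^2V/2$. By
\eqref{eq:tropp}, $\E e^\chi\le d$. Hence $\p(\chi>\log d+a)\le e^{-a}$ for
$a\ge0$, and $\E\chi_+^2\le\log^2d+2\log d+2\le\ell^2$.

Expanding the inequality $\Psi(\wh W)\le\Psi(W_0)+s^2$ gives
\begin{align*}
\nm{M\Q(\wh W-W_0)}_2^2\le{}&\scp{2sZ-s\theta V}{\wh W}-\gamma(\tr\wh W)^2\\
&-2s\scp Z{W_0}+s\theta\scp V{W_0}+\gamma(\tr W_0)^2+s^2 .
\end{align*}
Since $\wh W\succeq0$, the first line on the right is at most
\[
\frac{2s\chi_+}{\theta}\tr\wh W-\gamma(\tr\wh W)^2
\le\frac{s^2\chi_+^2}{\theta^2\gamma}.
\]
Take expectations and use $\E Z=0$. \qed

\section{Proof of Theorem \ref{thm:main}}

We record two elementary bounds. By the spectral theorem,
$\nm{\Q(W)}_2\le L\nm W_1$. Next,
$\nm{F_j(y)-v}_2^2\le\Psi(\wh W)\le\Psi(0)\le\nm v_2^2$, so for every input $y$,
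\begin{equation}\label{eq:growth}
\nm{F_j(y)}_2\le2\nm y_2+2\tau_j\nm\omega_2 .
\end{equation}
We prove by induction on $j$ that, for standard Gaussian $G\in\R^{d\times R_j}$
and $\mu=\Q(GG^\T)$,
\begin{equation}\label{eq:induction}
\E\nm{F_j(\mu+\tau_j\xi)-\mu}_2^2\le\tau_j^2N_j .
\end{equation}
For $j=0$ the left side is at most
$L^2\E\nm G_2^4\le3L^2R_0^2d^2\le27k^2\rho^2\sigma^2\le\tau_0^2N_0$.

Let $j\ge1$, and write $R=R_j$, $\tau=\tau_{j-1}$ and $\bar N=N_{j-1}$. The
vectors $\xi'=u-\mu$ and $v-\mu$ are jointly Gaussian and uncorrelated. So they
are independent of each other and of $G$, with covariances $(k+1)\tau_j^2I$ and
$s^2I$. Since $\Lambda\ge k+1$, we have $b^2\ge k\tau^2/(k+1)$.

Let $(G',\zeta)$ be one of the pairs drawn by the algorithm. Put
\[
\mu^+=\Q(GG^\T+G'G'^\T),\qquad e=F_{j-1}(\mu^++\xi'+b\zeta)-\mu^+ .
\]
The matrix $(G,G')$ has $R_{j-1}$ columns, and $\xi'+b\zeta\sim N(0,\tau^2I)$.
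The induction hypothesis therefore gives
\begin{equation}\label{eq:e}
\E\nm e_2^2\le\tau^2\bar N .
\end{equation}

\paragraph{Step 1: the mean Jacobian is small.}
Let $A=\E[\wh A\mid G,\xi']$. Since $\zeta$ is centered and independent of
$(G,G',\xi')$, we have $A=b^{-1}\E[e\zeta^\T\mid G,\xi']$. The coordinates of
$\zeta$ are orthonormal in $L^2$. Bessel's inequality, applied conditionally to
each coordinate of $e$, gives
\begin{equation}\label{eq:A}
\E\nm A_2^2\le b^{-2}\E\nm e_2^2\le(1+1/k)\bar N .
\end{equation}

\paragraph{Step 2: the mean Jacobian almost fixes the tangent space.}
Let $J$ be the $n\times dR$ Jacobian of $G\mapsto\Q(GG^\T)$. Let
$\bar F(z)=\E F_{j-1}(z+b\zeta)$, where the expectation includes the internal
randomness of $F_{j-1}$. By \eqref{eq:growth}, $\bar F$ is smooth, and
\[
D\bar F(z)=b^{-1}\E[F_{j-1}(z+b\zeta)\zeta^\T]
\]
has linear growth. Fix $\xi'$ and put
\[
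f(G,G')=\bar F(\mu^++\xi')-\mu^+,\qquad \bar f(G)=\E_{G'}f(G,G').
\]
The Jacobian of $\mu^+$ with respect to $G$ is $J$, which does not depend on
$G'$. Hence $D\bar f(G)=(A-I)J$.

The function $f$ depends only on $GG^\T+G'G'^\T$. If all columns of $G$ but one
are fixed, it is invariant under rotations of that column together with the two
columns of $G'$. Apply Lemma \ref{lem:smooth} to each coordinate of $f$ and each
of the $R$ columns, sum, and integrate over the fixed variables. Since
$f=\E[e\mid G,G',\xi']$, Jensen's inequality and \eqref{eq:e} give
\begin{equation}\label{eq:AJ}
\E\nm{(I-A)J}_2^2\le R\,\E\nm{f}_2^2\le R\tau^2\bar N .
\end{equation}

\paragraph{Step 3: sampling and clipping.}
Given $(G,\xi')$, the matrix $\wh A$ is an average of $K$ i.i.d.\ terms with
mean $A$. By \eqref{eq:growth}, $L\le\rho\tau$ and $b^2\ge\tau^2/2$,
\[
\E[\nm{\wh A-A}_2^2\mid G,\xi']\le
K^{-1}(kdn\rho)^C\big(1+\nm G_2^4+\nm{\xi'}_2^2/\tau^2\big)
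\]
with $C$ absolute. Also $\nm J_\infty\le2L\nm G_2\le2\rho\tau\nm G_2$. So for
$C_1$ large enough,
\[
\E\nm{\wh A-A}_2^2\le1/k,\qquad \E\nm{(\wh A-A)J}_2^2\le\tau^2 .
\]
By construction, $M^2\preceq(I-\wh A)^\T(I-\wh A)$, so
$\nm{MJ}_2\le\nm{(I-\wh A)J}_2$. If $z$ is a unit right singular vector of
$I-\wh A$ with singular value $a$, then
$\nm{(I-M)z}_2=(1-a)_+\le\nm{\wh Az}_2$. Hence $\nm{I-M}_2\le\nm{\wh A}_2$.
Since $\wh A-A$ is conditionally centered, \eqref{eq:A} and \eqref{eq:AJ} give
\begin{equation}\label{eq:M}
\E\nm{I-M}_2^2\le(1+2/k)\bar N,\qquad \E\nm{MJ}_2^2\le2R\tau^2\bar N .
\end{equation}

\paragraph{Step 4: the new risk.}
We have
\[
F_j(y)-\mu=(I-M)(v-\mu)+M\Q(\wh W-GG^\T),
\]
and $v-\mu$ is independent of $(G,M)$. By \eqref{eq:M}, the first term has mean
square
\[
s^2\E\nm{I-M}_2^2\le(1+2/k)^2\tau_j^2\bar N .
\]
The $i$-th row of $MJ$ is the gradient $2S_iG$ of $\scp{S_i}{GG^\T}$. Hence
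$\scp V{GG^\T}=\nm{MJ}_2^2/4$, whose mean is at most $R\tau^2\bar N/2$. Apply
Lemma \ref{lem:slow} conditionally on $(G,M)$, and use $\E\nm G_2^4\le3R^2d^2$.
With our choice of $\gamma$ and $\theta$, the second term has mean square at
most
\[
\frac{s\theta R\tau^2\bar N}2+\frac{4s\ell Rd}\theta+s^2
=2sR\tau\sqrt{2\ell d\bar N}+s^2
\le8k\Lambda\tau_j^2\sqrt{\ell d\bar N}
\le\frac{\tau_j^2\bar N}{k^2}.
\]
Here we used $s^2\le2\tau_j^2$, $\tau=\Lambda\tau_j$, $R\le2k-1$ and
$\bar N\ge64k^6\Lambda^2\ell d$. By Minkowski's inequality, the risk is at most
$(1+3/k)^2\tau_j^2\bar N=\tau_j^2N_j$. This proves \eqref{eq:induction}.

For $j=k$ we have $R=1$ and $\tau_k=\sigma$, and $N_k\le e^6N_0\le N$ if $C_0$
is large. This gives \eqref{eq:risk}. Since $2\Lambda^2\le N$, \eqref{eq:M}
gives \eqref{eq:tangent}.

\paragraph{Running time.}
The gradient of $\Psi$ is Lipschitz with constant $2d(L^2+\gamma)$. Every
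minimizer $W$ over the positive semidefinite cone satisfies
$\gamma\nm W_2^2\le\Psi(0)\le\nm v_2^2$. With the inverse Lipschitz constant as
step size, projected gradient descent from $0$ never increases $\Psi$, and after
$i$ steps it is within $d(1+L^2/\gamma)\nm v_2^2/i$ of the minimum
\citep[Theorem 3.1]{BT}. Since $\theta\le1/\sigma$ and $s\ge\sigma$, we have
$L^2/\gamma\le2k\rho^2$.

In every recursive call, $v$ is the original input $y$ plus simulated terms, and
$\E\nm v_2^2/s^2\le(kdn\rho)^C(1+\nm y_2^2/\sigma^2)$. There are at most $2K^k$
calls, which gives the stated bound. \qed

\section{Proof of Lemma \ref{lem:amplify}}

Let $f(\Gamma)\in[0,1]$ be the failure probability of the procedure given
$\Gamma$. It depends only on $\Gamma\Gamma^\T$, and $\E f^2\le1/250$. Let
$\bar f(x)$ be its mean given that the first column of $\Gamma$ is $x$. Let
$\mathcal B=\{\bar f>1/4\}$ have Gaussian measure $\beta$. We claim that
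$\beta\le e^{-t}$, and we may assume that $\beta>0$.

Let $z,z'$ be independent and uniform on the unit sphere of $\R^R$, and put
$\varrho=\scp z{z'}$. As in the proof of Lemma \ref{lem:smooth},
\[
(\beta/4)^2\le\big(\E[f(\Gamma)\mathbf 1_{\mathcal B}(\Gamma z)]\big)^2
\le\tfrac1{250}\,\p(\Gamma z\in\mathcal B,\ \Gamma z'\in\mathcal B).
\]
By Gaussian hypercontractivity \citep[Chapter 11]{OD}, two $\varrho$-correlated
standard Gaussian vectors both lie in $\mathcal B$ with probability at most
$\beta^{2/(1+|\varrho|)}\le\beta^{2-2|\varrho|}$. The even moments of $\varrho$
are at most those of $N(0,1/R)$, so $\E e^{a|\varrho|}\le2e^{a^2/(2R)}$.
Therefore
\[
\tfrac1{16}\le\tfrac2{250}\exp\big(2\log^2(1/\beta)/R\big).
\]
Since $250/32>e^2$, it follows that $\log(1/\beta)\ge\sqrt R\ge t$.

Now let $y=q(x)+\sigma\xi$. Draw standard Gaussian vectors
$\omega_1,\dots,\omega_T$ with average $\bar\omega$. Given $x$, the vectors
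$y+\sqrt T\sigma(\omega_l-\bar\omega)$ are i.i.d.\ $N(q(x),T\sigma^2I)$. To the
$l$-th one add $\Q(G'_lG_l'^\T)$, with a fresh standard Gaussian
$G'_l\in\R^{d\times(R-1)}$. Run the procedure and subtract
$\mathcal T(G'_lG_l'^\T)$ from its output.

For $x\notin\mathcal B$, the $T$ results are independent, and each is within
$\delta$ of $\mathcal T(xx^\T)$ with probability at least $3/4$. By Hoeffding's
inequality, more than half of them are, except with probability
$e^{-T/8}\le e^{-t}$. Return a result that is within $2\delta$ of more than half
of the results. \qed

\section{From Gaussian factors to density matrices}\label{app:transfer}

A \emph{model with $r$ columns} is a map $\PP(G)=\sum_{c=1}^rw_cg_cg_c^H$, where
$G=(g_1,\dots,g_r)\in\C^{m\times r}$ is standard Gaussian and the weights
$w_c\in[0,1]$ are known. It is a linear function of $xx^\T$, where
$x\in\R^{2mr}$ lists the real Gaussian variables in $G$.

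Given $\eta\in(0,1]$, let $\mathfrak P$ be the following list of models. For
each $r\le m$, take $w_c=1/(mr-1)$. For each $r\le r_0$ and each $\phi'$ in an
$\eta/4$-net of $\Delta^r$ in the $\ell_1$-norm, take $w_c=\phi'_c/(m-r)$. The
size of $\mathfrak P$ is polynomial in $m/\eta$.

\begin{lemma}\label{lem:couple}
For each law in Condition \ref{cond:target} there are a model
$\PP\in\mathfrak P$ with $r$ columns, a function $B(G)$, and an event $\Omega$
determined by $G$, such that
\[
\p(\Omega)\ge\tfrac12\big(\eta/(8m^2)\big)^{r_0^2}.
\]
Given $\Omega$, the matrix $B(G)$ has the law of $B^*$, and
$\nm{\PP(G)-B(G)}_1\le\eta$.
\end{lemma}

\begin{proof}
In case (H) let $(m',r')=(m,r)$. In case (W), view $G$ as a single column and
let $(m',r')=(mr,1)$. The matrix $\Sigma=G^HG$ is independent of the uniformly
distributed frame $U=G\Sigma^{-1/2}$. Its density on the positive cone of
$\HH^{r'}$ is proportional to $\det(\Sigma)^{m'-r'}e^{-\tr\Sigma}$. This density
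is log-concave, with mode $\Sigma_0=(m'-r')I$.

By Markov's inequality, the set $\{\Sigma\succeq0:\tr\Sigma\le2m^2\}$ has
probability at least $1/2$. Contracting it towards $\Sigma_0$ by the factor
$\eta/(8m^2)$ does not decrease the density, and maps it into
$\Omega=\{\nm{\Sigma-\Sigma_0}_\infty\le\eta/4\}$. Since $\HH^{r'}$ has dimension
$r'^2\le r_0^2$, the bound on $\p(\Omega)$ follows.

In case (W) put $B(G)=\sum_cg_cg_c^H/\nm G_2^2$, which is a function of $U$. On
$\Omega$ we have $\nm{\PP(G)-B(G)}_1=|\nm G_2^2/(mr-1)-1|\le\eta$.

In case (H) put $B(G)=U\diag(\phi)U^H$ and take $\phi'$ nearest to $\phi$. Then
$\PP(G)=US\diag(\phi')SU^H$ with $S=(\Sigma/(m-r))^{1/2}$. On $\Omega$ we have
$\nm{S-I}_\infty\le\eta/4$, so $\nm{\PP(G)-B(G)}_1\le3\eta/4+\eta/4$.
\end{proof}

\paragraph{Transfer of guarantees.}
Put $L_\X=\max_{B\in\Dm}\nm{\X(B)}_2$, so that
$\nm{\X(\Phi)}_2\le L_\X\nm\Phi_1$. Let $\eta$ be a fixed negative power of $m$
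with $L_\X\eta\le\sigma$, and let $t=m^{\epsilon/4}$. Let $\PP$ be the model
from Lemma \ref{lem:couple}. Suppose that a procedure, given
$\X(\PP(G))+\sigma\xi$, is within $\delta$ of $\X(\PP(G))$ except with
probability $2e^{-t}$.

On $\Omega$, replacing the input by $\X(B(G))+\sigma\xi$ shifts its mean by at
most $\sigma$. The likelihood ratio of this shift has second moment at most
$\exp(1)$. By Cauchy--Schwarz, the procedure applied to \eqref{eq:model} is
within $\delta+\sigma$ of $\X(B^*)$, except with probability
\begin{equation}\label{eq:transfer}
\big(2\exp(1-t)/\p(\Omega)\big)^{1/2}\le\tfrac12\exp(-m^{\epsilon/5}).
\end{equation}
In the same way, a procedure that is within $\delta$ of $\PP(G)$ in Frobenius
norm, except with probability $2e^{-t}$, is within $\delta+\eta$ of $B^*$,
except with probability \eqref{eq:transfer}.

\section{Proof of Theorem \ref{thm:pred}}

Take $\eta=m^{-\alpha}$ and $t=m^{\epsilon/4}$, and let $R,T$ be as in Lemma
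\ref{lem:amplify}. Split $Y$ into $Y'=Y+\sigma\omega$ and $Y''=Y-\sigma\omega$,
with $\omega$ standard Gaussian. These have independent noises of level
$\sqrt2\sigma$.

Let $\PP\in\mathfrak P$ have $r$ columns. The sum of $R$ independent copies of
$\X(\PP(G))$ is a quadratic map of $2mrR\le4rm^{1+\epsilon/2}$ real Gaussian
variables, with $L\le L_\X$. Apply Theorem \ref{thm:main} to it at noise level
$\sqrt{2T}\sigma$, with $\rho=4m^{\alpha+3}$. For a large constant $k$,
\begin{equation}\label{eq:N}
N\le Crm^{1+2\epsilon/3}.
\end{equation}
By Markov's inequality, Lemma \ref{lem:amplify} applies with $\mathcal T=\Q$ and
\[
\delta^2=500\,T\sigma^2N\le C\sigma^2rm^{1+11\epsilon/12}.
\]
Run the resulting procedure on $Y'$ for every $\PP\in\mathfrak P$, and call the
outputs $\wh\mu_\PP$. Let $\mu=\X(B^*)$, and let $\PP^*$ be the model from Lemma
\ref{lem:couple}. By Appendix \ref{app:transfer}, we have
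$\nm{\wh\mu_{\PP^*}-\mu}_2\le3\delta+\sqrt2\sigma$, except with probability
\eqref{eq:transfer}.

Let $\wh\mu$ be the output nearest to $Y''$. Then
\[
\nm{\wh\mu-\mu}_2^2-\nm{\wh\mu_{\PP^*}-\mu}_2^2
\le2\scp{Y''-\mu}{\wh\mu-\wh\mu_{\PP^*}} .
\]
The noise $Y''-\mu$ is independent of all the outputs. So, except with
probability $|\mathfrak P|e^{-m/2}$, its component along each of the directions
$\wh\mu_\PP-\wh\mu_{\PP^*}$ is at most $\sigma\sqrt{2m}$. By the triangle
inequality, it follows that
\[
\nm{\wh\mu-\mu}_2\le\nm{\wh\mu_{\PP^*}-\mu}_2+2\sigma\sqrt{2m}.
\]
Finally, let $\wh B$ minimize the convex function $\nm{\X(B)-\wh\mu}_2$ over
$\Dm$ up to an additive error $\sigma$. Then
$\nm{\X(\wh B)-\mu}_2\le2\nm{\wh\mu-\mu}_2+\sigma$. The square of the right side
is at most $C\sigma^2rm^{1+11\epsilon/12}\le\sigma^2rm^{1+\epsilon}$. \qed

\section{Proof of Theorem \ref{thm:exact}}

If $rm^\epsilon\ge m$, then $\X$ is injective and we solve a linear system. So
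let $r<m^{1-\epsilon}$. By passing to an orthonormal basis of the range of $\X$,
we may assume that $n\le m^2$. Put $\kappa=m^{-\alpha}$, and note that
$L_\X\le1$. For an orthogonal projection $P$ of rank $h$, let
\[
\TT(P)=\{\Phi\in\HH^m:(I-P)\Phi(I-P)=0\}.
\]
This space has dimension $h(2m-h)\ge hm$, and its elements have rank at most
$2h$.

In Steps 1 and 2 we add artificial noise of level $\sigma=m^{-4\alpha-7}$ to
$Y$. We take $\eta=\sigma$ and $t=m^{\epsilon/4}$, and we let $R,T$ be as in
Lemma \ref{lem:amplify}.

\paragraph{Step 1: a small subspace.}
Fix a model in $\mathfrak P$ with $r$ columns. Let
$B=\sum_{c=1}^{rR}w_cg_cg_c^H$ be the sum of $R$ independent copies of it, and
let $y=\X(B)+\tau\xi$ with $\tau=\sqrt T\sigma$. Apply Theorem \ref{thm:main} to
the quadratic map $q=\X(B)$. For a large constant $k$, \eqref{eq:N} holds, and
in particular $N\le m^2$. By Markov's inequality, with probability at least
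$1-1/250$,
\begin{equation}\label{eq:good}
\nm{I-M}_2^2\le CN,\quad \nm{M\,Dq}_2\le C\tau m^2,\quad
\sum_c\nm{g_c}_2^2\le Cm^2,\quad \nm\xi_2\le Cm .
\end{equation}
Put $S_i=\sum_lM_{il}X_l$ and $V=\sum_iS_i^2$, which are now elements of
$\HH^m$. Let $P$ be the spectral projection of $V$ for the eigenvalues at most
$\kappa^2/(8m)$. We claim that on the event \eqref{eq:good}, the rank of $P$ is
less than $h=\lfloor rm^\epsilon/2\rfloor$.

Otherwise take a projection $P_0\preceq P$ of rank $h$. The orthogonal
projection of $S_i$ on $\TT(P_0)$ has squared norm at most $2\nm{S_iP_0}_2^2$.
So for $\Phi\in\TT(P_0)$, Condition \ref{cond:poly} gives
\[
\nm{M\X(\Phi)}_2^2=\sum_i\scp{S_i}\Phi^2\le2\tr(P_0V)\nm\Phi_2^2
\le\tfrac14\kappa^2\nm\Phi_2^2\le\tfrac14\nm{\X(\Phi)}_2^2 .
\]
Thus $\nm{(I-M)z}_2\ge\nm z_2/2$ on the space $\X(\TT(P_0))$, whose dimension is
at least $hm$. This gives $\nm{I-M}_2^2\ge hm/4$, which contradicts
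\eqref{eq:N} and \eqref{eq:good} for large $m$.

\paragraph{Step 2: a first estimate.}
Differentiating $\scp{S_i}B=\sum_cw_c\,g_c^HS_ig_c$ shows that
\[
\nm{M\,Dq}_2^2=2\sum_cw_c^2\,g_c^HVg_c
\ge\frac{\kappa^2}{4m}\sum_cw_c^2\nm{(I-P)g_c}_2^2 .
\]
By Cauchy--Schwarz and \eqref{eq:good},
\[
\nm{B-PBP}_1\le2\sum_cw_c\nm{(I-P)g_c}_2\nm{g_c}_2\le C\tau m^{7/2}/\kappa .
\]
Let $\wt B$ be the least squares fit to $y$ over $\{\Phi:\Phi=P\Phi P\}$.
Condition \ref{cond:poly} applies on this space by Step 1. Hence
\[
\kappa\nm{\wt B-PBP}_2\le\nm{y-\X(PBP)}_2\le\tau\nm\xi_2+\nm{B-PBP}_1 .
\]
Since $\tau\le Cm^{1/8}\sigma$, we obtain
$\nm{\wt B-B}_2\le C\tau m^{7/2}/\kappa^2\le m^{-2\alpha-3}$.

We now apply Lemma \ref{lem:amplify}, with $\mathcal T(xx^\T)=\PP(G)$, and then
Appendix \ref{app:transfer}. Doing so for every model with $r$ columns gives a
list of Hermitian matrices of polynomial size. Except with probability
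\eqref{eq:transfer}, one of them is within
$3m^{-2\alpha-3}+\eta\le m^{-2\alpha-2}$ of $B^*$.

\paragraph{Step 3: refinement.}
The $r$ non-zero eigenvalues of $B^*$ are at least $m^{-\alpha}$. In case (H)
this is assumed. In case (W), the standard bounds $s_{\min}(G)\ge\sqrt m/2$ and
$\nm G_2^2\le2mr$ fail with probability at most $e^{-cm}$, and they imply that
these eigenvalues are at least $1/(8r)\ge1/m$.

Given a matrix $\wt B$, let $P$ project on the eigenvectors of its $r$ largest
eigenvalues. Let $\wt B^+$ be the least squares fit to the noiseless $Y$ over
$\TT(P)$. Suppose that $\nm{\wt B-B^*}_2\le\delta$. By Weyl's inequality, the
other eigenvalues of $\wt B$ lie in $[-\delta,\delta]$, so
$\nm{(I-P)B^*}_\infty\le2\delta$. Since $B^*\preceq m^\alpha(B^*)^2$, the matrix
$\Phi=(I-P)B^*(I-P)$ satisfies $\nm\Phi_1\le4m^{\alpha+1}\delta^2$. Now
$B^*-\Phi\in\TT(P)$, and $\wt B^+-B^*$ has rank at most $3r$. Therefore
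\[
\nm{\wt B^+-B^*}_2\le\kappa^{-1}\nm{\X(\wt B^+-B^*)}_2
\le\kappa^{-1}\nm{\X(\Phi)}_2\le4m^{2\alpha+1}\delta^2 .
\]
Starting from $\delta=m^{-2\alpha-2}$, the error after $i$ such steps is at most
$\kappa\,2^{-2^i}$.

Run this iteration from every matrix in the list, and let $\wh B_i$ be the
$i$-th iterate with the smallest residual. That residual is at most
$\kappa\,2^{-2^i}$, and $\wh B_i-B^*$ has rank at most $3r$. Condition
\ref{cond:poly} gives $\nm{\wh B_i-B^*}_2\le2^{-2^i}$. \qed

\section{Proof of Corollary \ref{cor:pac}}

Let $y_0=\scp{X_0}{B^*}\in[-1,1]$. Put $p=\lceil\log_2(\sqrt n/\sigma)\rceil$
and $\sigma_j=2^{p-j}\sigma$ for $0\le j\le p$. Round $j$ receives a number
$z_j$. It adds fresh noise to $Y$ to reach the level $\sigma_j$, appends the
observation $(X_0,z_j)$, and permutes the $n+1$ observations at random. It then
computes $\wh B$ from Theorem \ref{thm:pred}, with parameters $\epsilon/2$ and
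$2\alpha$, and returns $a_j=\scp{X_0}{\wh B}$. With independent
$\zeta_j\sim N(0,1)$, we set
\[
z_0=\sigma_0\zeta_0,\qquad z_{j+1}=a_j+\sigma_{j+1}\zeta_{j+1},\qquad
\wh y_0=a_p .
\]

In the \emph{ideal} round $j$, the input is $z_j=y_0+\sigma_j\zeta_j$ instead.
The $n+1$ observations are then exchangeable, and Theorem \ref{thm:pred} gives
\begin{equation}\label{eq:ideal}
\E\min\{2,(a_j-y_0)^2/\sigma_j^2\}\le
\beta:=rm^{1+\epsilon/2}/n+2\exp(-m^{\epsilon/10}).
\end{equation}
We compare the actual and the ideal law of $(B^*,X_0,\dots,X_n,Y,z_j)$ in
Hellinger distance, the $L^2$ distance between square roots of densities. The
squared distance between $N(a,s^2)$ and $N(a',s^2)$ is at most
$\min\{2,(a-a')^2/(4s^2)\}$. For $j=0$, the distance between the two laws is
therefore at most $1/(2\sigma_0)\le\sqrt\beta$.

Since $\sigma_{j+1}=\sigma_j/2$, \eqref{eq:ideal} shows that one round maps the
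ideal law for $j$ to within $\sqrt\beta$ of the ideal law for $j+1$. By data
processing and the triangle inequality, the distance for $j=p$ is at most
$(p+1)\sqrt\beta$.

The event $|a_p-y_0|>\sigma$ has ideal probability at most $\beta$, by
\eqref{eq:ideal}. The square roots of its two probabilities differ by at most
the Hellinger distance. So its actual probability is at most $(p+2)^2\beta$.
Since $p=O(\log m)$ and $n\le m^\alpha$, this is at most $rm^{1+\epsilon}/n$ for
large $m$. \qed

\end{document}
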